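\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\tM}{\widetilde M}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\area}{\operatorname{area}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Knot Floer homology detects the torus knots $T(2,2g+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that knot Floer homology detects the torus knot $T(2,2g+1)$ for every $g$. This was known for the trefoil and the cinquefoil. We first show, for every hyperbolic L-space knot, that the closed orbits of the monodromy flow have non-negative rotation number. This uses a taut foliation built from minimal surfaces. We then study the orbits of period two with embedded contact homology.
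\end{abstract}

\section{Introduction}

Knot Floer homology assigns to a knot $K\subset S^3$ a bigraded vector space $\HFK(K)$, taken here over $\Z/2$. It determines the genus of $K$ \cite{OS-genus}, but in general not the knot. For instance, $T(3,4)$ has the same groups as a cable of the trefoil \cite{HW}. Up to mirror image, two non-trivial torus knots are known to be detected.

\begin{thm}[Ghiggini \cite{Gh}]\label{trefoil}
Knot Floer homology detects $T(2,3)$.
\end{thm}

\begin{thm}[Farber--Reinoso--Wang \cite{FRW}]\label{cinquefoil}
Knot Floer homology detects $T(2,5)$.
\end{thm}

Theorem \ref{trefoil} rests on the top Alexander grading, which detects fibredness \cite{Gh,Ni}. Theorem \ref{cinquefoil} rests on the next one, which bounds the number of fixed points of the monodromy \cite{BHS,Ni-fix,GS}, and on a train track analysis special to genus two. In this article we treat the whole family.

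\begin{thm}\label{main}
Let $g\ge1$. If $\HFK(K)\cong\HFK(T(2,2g+1))$ as bigraded vector spaces, then $K=T(2,2g+1)$.
\end{thm}

An \emph{L-space knot} is a knot with a positive L-space surgery. Theorem \ref{main} says that $T(2,2g+1)$ is the only L-space knot with its Alexander polynomial. The following consequence was proved for alternating knots by Ozsv\'ath and Szab\'o \cite{OS-lens}.

\begin{cor}\label{thin}
The only non-trivial L-space knots with thin knot Floer homology are the knots $T(2,2g+1)$.
\end{cor}

The main ingredient concerns all hyperbolic L-space knots. The exterior of such a knot carries the suspension flow of a pseudo-Anosov map. The \emph{rotation number} $\rho(\gamma)$ of a closed orbit is the number of turns made by its stable prongs in one period, measured in a global trivialisation of the contact structure of $S^3$.

\begin{thm}\label{rotation}
If $K$ is a hyperbolic L-space knot, then $\rho(\gamma)\ge0$ for every closed orbit $\gamma$ of its suspension flow.
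\end{thm}

To prove Theorem \ref{rotation} we turn an action of the knot group on the line into a taut foliation with boundary slope $2g-1$. As in \cite{Gh}, Floer homology then restricts the Euler class of the foliation. For Theorem \ref{main} we use the $U$-map of embedded contact homology, which gives a holomorphic curve asymptotic to an orbit of period two. Theorem \ref{rotation} forces this curve to have genus one, and we show that the resulting dynamics cannot come from an L-space knot.

Several ideas are borrowed. The action on the line goes back to Nielsen, and Boyer, Gordon and Hu used such actions to detect slopes \cite{BGH}. The Euler class computation is modelled on Hu \cite{Hu}, with a Seifert piece taken from Boyer and Clay \cite{BC}. The exchange arguments are those of Meeks and Yau \cite{MY}. Obtaining surfaces of section from the $U$-map follows \cite{HT,CHP}, and a hyperelliptic involution was already central in \cite{BHS,FRW}.

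\section{Overview of the tools}

\subsection{L-space knots}

Alexander polynomials of fibred knots are normalised to have constant term $1$.

\begin{thm}\label{facts}
Let $K$ be an L-space knot of genus $g\ge1$.
\begin{enumerate}
\item $K$ is fibred, supports the tight contact structure, and has $\tau(K)=g$ \cite{Gh,Ni,OS-lens,He}.
\item $\Delta_K(t)/(1-t)=\sum_j t^{s_j}$, where $0=s_0<s_1<\cdots$ and $s_j\ge2j$ for $j\le g$ \cite{OS-lens,Kr}.
\item The L-space slopes form the interval $[2g-1,\infty]$. For slopes in its interior the dual knot is Floer simple, so its rank in each Alexander grading is the absolute value of the Euler characteristic \cite{RR}.
\item The $(p,q)$-cable of $K$, with winding number $p$, is an L-space knot if and only if $q/p\ge2g-1$ \cite{He,Hom}.
\item $K$ has no essential Conway sphere \cite{LMZ}.
\item If $K$ is hyperbolic, its pseudo-Anosov monodromy has no interior fixed point \cite{Ni-fix,GS}, and its degeneracy locus is $d\mu+\lambda$ for an integer $d\ge2$ (see \cite[Lemma 3.4]{SS}).
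\end{enumerate}
\end{thm}

\subsection{The suspension flow}

Let $K$ be a hyperbolic L-space knot with exterior $M$, fibre $\Sigma$, group $G$ and suspension flow $\Phi$. Put $\deg\gamma=\lk(\gamma,K)$. On $M$ we identify the contact structure $\xi$ with the tangent planes of the fibres. Fix a nowhere vanishing section $v$ of $\xi$ over $S^3$. If $\theta(\gamma)$ is the rotation of the prongs of $\gamma$ in the Seifert framing, then $\theta=\rho+\slk$.

Let $\gamma_i$ be the singular orbits, with $p_i\ge3$ prongs. Counting the half-turns of the stable line field relative to $v$ defines a class $n\in H^1(M\setminus\bigcup\gamma_i;\Z)$. It takes the value $2-p_i$ on a meridian of $\gamma_i$. It takes the value $1$ on $\mu$, because $\mu$ crosses the degeneracy locus once. Hence
\begin{equation}\label{rho}
2\rho(\gamma)=n(\gamma)=\deg\gamma-\sum_i(p_i-2)\lk(\gamma,\gamma_i).
\end{equation}
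This also holds for singular orbits, with $\lk(\gamma_i,\gamma_i)=\theta(\gamma_i)$. We put $\rho(K)=\frac12n(d\mu+\lambda)=d-2g+1$.

\begin{lemma}\label{action}
$G$ acts on $\R$ by increasing homeomorphisms commuting with integer translations, so that:
\begin{enumerate}
\item the translation numbers of $\mu$, $\lambda$ and a closed orbit $\gamma$ are $1$, $1-2g$ and $\rho(\gamma)$;
\item all point stabilisers are trivial or infinite cyclic, and a generic one is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the interiors of the fibres hyperbolic metrics of finite area. Geodesic rays identify the circle bundle of $\xi$ with the flat bundle whose fibre is the circle at infinity of $\widetilde\Sigma$. The section $v$ lifts the action on this circle to $\R$, which we orient clockwise.

If an element fixes a point at infinity, its translation number is the winding, relative to $v$, of the direction towards that point. For the cusp this winding is $1$ along $\mu$ and $\chi(\Sigma)$ along $\lambda$. For a power of $\gamma$ we use the end of a stable prong, since the prong is isotopic to the geodesic ray with the same end.

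A stabiliser meets $\pi_1(\Sigma)$ in a cyclic group, so it is solvable. As $M$ is hyperbolic, it is cyclic or peripheral. The translation number is a non-zero homomorphism on the peripheral subgroup, so the stabiliser is cyclic in both cases. Finally, each non-trivial element has a nowhere dense fixed set.
\end{proof}

\subsection{Embedded contact homology}\label{ss:ech}

We refer to \cite{Hut}. The complex of a non-degenerate contact form on the tight $S^3$ is generated by orbit sets, in which hyperbolic orbits have multiplicity one. It is graded by the ECH index $I$. The differential counts holomorphic curves in $\R\times S^3$ with $I=1$, and $U$ counts those with $I=2$ through a base point. Apart from trivial cylinders, each of these is a single embedded curve of Fredholm index $I$.

The homology has one generator in each non-negative even degree, and $\ker U$ is spanned by $[\emptyset]$. With Conley--Zehnder indices computed using $v$, a curve $C$ and a simple orbit $\gamma$ satisfy
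\begin{equation}\label{index}
\operatorname{ind}C=-\chi(C)+\sum_{\text{pos.\ ends}}\CZ-\sum_{\text{neg.\ ends}}\CZ,
\qquad I(\gamma)=\slk(\gamma)+\CZ(\gamma).
\end{equation}

An elliptic orbit $B$ with irrational rotation $\theta_B$ in the Seifert framing filters the complex by $B^jx\mapsto j\theta_B+\lk(x,B)$ \cite{Hut-mean}. A curve preserves the filtration level exactly when its non-trivial part avoids $\R\times B$ and has no end at $B$.

Let $L$ be a link of elliptic orbits, each with an invariant neighbourhood on which the flow is an irrational rotation. For $A\in H_1(S^3\setminus L)$, let $\mathcal C(L,A)$ be the complex of orbit sets of class $A$ and curves disjoint from $L$.

Choose an oriented slope $\sigma_i$ on each boundary torus. Inside the neighbourhoods one can turn the Reeb direction monotonically to $\sigma_i$ and obtain a sutured contact manifold $(X_L,\Gamma)$, with two sutures parallel to $\sigma_i$ on each torus; see \cite[Section 10]{CGH0}. The new closed orbits are peripheral, with classes between the Reeb direction and $\sigma_i$. Exactly one of them, which is hyperbolic, is parallel to $\sigma_i$. If no orbit set of class $A$ contains a new orbit, the blocking lemma of \cite{CGH0} identifies $\mathcal C(L,A)$ with the sutured complex in class $A$.

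\begin{thm}[{Colin--Ghiggini--Honda \cite[Theorem 5.1]{CGH}}]\label{sutured}
$ECH(X_L,\Gamma,A)\cong SFH(-X_L,-\Gamma,\mathfrak s_\xi+PD(A))$.
\end{thm}

For general sutured manifolds \cite{CGH} gives only a partial splitting, which depends on an identification of $R_+(\Gamma)$ with $R_-(\Gamma)$. Here, as for knots, it is complete because these surfaces are parallel unions of annuli.

\section{Taut foliations and rotation numbers}

In this section $K$ is any hyperbolic L-space knot, and $m=(2g-1)\mu+\lambda$.

By Lemma \ref{action}, $\mu$ acts freely on $\R$ and $m$ has fixed points. The peripheral action therefore suspends to a foliation of $\partial M$ with smooth leaves, positively transverse to the meridians, whose closed leaves have slope $m$. Extend its developing map to a continuous equivariant \emph{height function} $f\colon\tM\to\R$. Since the action commutes with integer translations, $f$ has uniformly bounded oscillation on sets of bounded diameter.

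Replace the cusp metric $dr^2+e^{-2r}g_0$ by $dr^2+\varphi(r)^2g_0$, with $\varphi$ strictly convex, and truncate where $\varphi'>0$. Then $M$ has non-positive curvature and strictly convex boundary. By the maximum principle, the fundamental group of a closed minimal surface in $M$ has non-cyclic image in $G$. It therefore fixes no point of $\R$, and $f$ is unbounded above and below on each lift of the surface.

\subsection{Minimising regions}

Fix $\varepsilon>0$. A \emph{window} is a compact strictly convex ball $W\subset\tM$ with smooth boundary, which may include pieces of $\partial\tM$. A \emph{region} $A$ in $W$ or in $\tM$ is a closed submanifold of codimension zero whose frontier $S(A)$ is a properly embedded surface. The \emph{trace} of a region in $W$ is $A\cap\partial W$. Define the energy
\[ E(S)=-\chi(S)+\varepsilon\area(S),\qquad E(A)=E(S(A)). \]
Differences of energies make sense for regions which agree outside a compact set.

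A region in $W$ is \emph{minimising} if $S(A)$ minimises $E$ among embedded surfaces with the same boundary and no closed component. Every smooth trace is realised by a minimising region. This follows from the solution of the embedded Plateau problem with bounded topology \cite{AS,MSY,Jo}, since a minimising sequence degenerates only by compressions. By convexity it does not matter whether competitors are confined to $W$, and a minimising region is minimising in every smaller window.

A \emph{ground state} is a region in $\tM$ which is minimising in every window and meets $\partial\tM$ in a sublevel set of $f$, possibly empty. A disc is \emph{light} if its area is less than $1/\varepsilon$.

In cut-and-paste arguments we treat surfaces as transverse. This is justified as in \cite{MY,FHS}, because tangencies of minimal surfaces are saddles.

\begin{lemma}\label{exchange}
Let $A$ and $B$ be minimising regions, possibly in different windows.
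\begin{enumerate}
\item If a light disc $\Delta$ meets $S(A)$ exactly in $\partial\Delta$, then $\partial\Delta$ bounds a disc of smaller area in $S(A)$.
\item Every component of $A\cap B$ meets the trace of $A$ or of $B$.
\item If the windows agree and the trace of $B$ is a neighbourhood of that of $A$, then $B$ is a neighbourhood of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Compressing along $\Delta$ lowers the energy, and so does discarding a closed component other than a sphere. Hence the compression splits off a sphere, and $\partial\Delta$ bounds a disc $\Delta'\subset S(A)$. Replacing $\Delta'$ by $\Delta$ and rounding the corner shows that $\area\Delta'<\area\Delta$.

(2) No closed curve of $S(A)\cap S(B)$ bounds a light disc in either surface. Indeed, such a disc lies in both windows by convexity, and one of least area is innermost and contradicts (1).

Suppose that a component of $A\cap B$ misses both traces, and remove it from $A$ and from $B$. This does not change the sum of the energies. Any sphere created contains two discs bounded by intersection curves, so it has non-negative energy. Discarding closed components and rounding corners lowers the sum, a contradiction.

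(3) Apply (2) to $A$ and the closure of the complement of $B$.
\end{proof}

\begin{lemma}\label{compactness}
Let $A_i$ be minimising regions. Suppose that on each compact set the trace of $A_i$ is eventually a sublevel set of $f|_{\partial\tM}$, possibly empty, at a level bounded above. Then a subsequence converges smoothly, with multiplicity one, to a ground state.
\end{lemma}

\begin{proof}
The surfaces are stable, so their curvature is locally bounded independently of $i$ and $\varepsilon$ \cite{Sch}. The estimate holds up to $\partial\tM$, where strict convexity confines the surface to a wedge along a curve of bounded geometry. So the surfaces subconverge to a lamination with non-compact leaves.

If two sheets converged to the same leaf, two adjacent sheets would be arbitrarily close over a disc of area $2/\varepsilon$. Replacing these two discs by the thin annulus between their boundaries would lower the energy by almost $2$. The convergence therefore has multiplicity one, and the limit is minimising.
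\end{proof}

Let $U$ be the union of a closed family of ground states. For a window $W$, consider the minimising regions whose trace is a neighbourhood of $U\cap\partial W$. We call them \emph{approximants}. By Lemma \ref{exchange} they are neighbourhoods of $U\cap W$, they are directed downwards, and they restrict to approximants in smaller windows. Their intersection $A_W$ therefore increases with $W$.

The \emph{hull} of $U$ is the closure of $\bigcup_WA_W$. It is a limit of approximants, so it is a ground state. It contains $U$ and has the same intersection with $\partial\tM$. Taking hulls is monotone and $G$-equivariant.

For a closed set $B$, let $B^\bullet$ be the union of $B$ with its \emph{cavities}, the bounded components of its complement.

\begin{lemma}\label{union}
Let $C$ be a minimising region and $B=B^\bullet$ a piecewise smooth region, both disjoint from $\partial\tM$. Suppose that the trace of $C$ lies in the interior of $B$ and meets every component of $B\cap C$. Then $E((B\cup C)^\bullet)\le E(B)$.
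\end{lemma}

\begin{proof}
We use induction on the number of curves in $S(B)\cap S(C)$.

Suppose that none of them bounds a light disc in either surface. Then the closed components of $S(B\cap C)$ and the boundaries of the cavities of $B\cup C$ have non-negative energy. So $E(B\cap C)\ge E(C)$, and the claim follows from
\[ E(B\cup C)+E(B\cap C)=E(B)+E(C). \]

Otherwise take a light disc $\Delta$ of least area. It is innermost, and it lies in $S(C)$ by Lemma \ref{exchange}(1).

If $\Delta$ lies outside $B$, add a thin neighbourhood of $\Delta$ to $B$ and fill any cavity. By the choice of $\Delta$ this does not increase $E(B)$, and it does not change $E((B\cup C)^\bullet)$, up to arbitrarily small errors.

If $\Delta$ lies inside $B$, cut $B$ along $\Delta$. This lowers $E(B)$ by $2-2\varepsilon\area\Delta$. It lowers $E((B\cup C)^\bullet)$ by the same amount, or not at all if $\partial\Delta$ lies on a cavity.

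In both cases the hypotheses persist, a curve disappears, and the new inequality implies the old one.
\end{proof}

\subsection{A height estimate}

A \emph{mountain} is a non-empty ground state, disjoint from $\partial\tM$, on which $f$ is bounded above.

\begin{prop}\label{mountain}
There are no mountains.
\end{prop}

\begin{proof}
Suppose otherwise. We will sweep out an invariant region without increasing the energy, although its boundary has positive energy.

\emph{Step 1: the invariant region.} Let $\mathcal V$ be the set of $G$-invariant ground states which are disjoint from $\partial\tM$ and contain a mountain. It contains the hull of the union of all ground states disjoint from $\partial\tM$. By Lemma \ref{compactness}, the quotients $V/G$ for $V\in\mathcal V$ have uniformly bounded geometry, and $E(\partial V/G)\ge e_0$ for some $e_0>0$.

Fix $\eta>0$, small in terms of these bounds and $\varepsilon$. Let $V_\eta$ denote $V$ minus the $\eta$-collar of $\partial V$. Choose $V\in\mathcal V$ with the volume of $V/G$ so close to the infimum that every member of $\mathcal V$ inside $V$ is a neighbourhood of $V_\eta$.

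Let $A_t$ be the hull of the union of all ground states contained in $V\cap\{f\le t\}$. None of these ground states touches $\partial V$, since its frontier would then contain a component of $\partial V$, on which $f$ is unbounded. Hence $A_t\subset V$. The family is increasing and $gA_t=A_{gt}$. The sets $V_-=\bigcap A_t$ and $V_+=\overline{\bigcup A_t}$ are invariant ground states, and $V_+\in\mathcal V$.

\emph{Step 2: $V_-$ is not empty.} Suppose it is. Put $A_t^+=\bigcap_{s>t}A_s$ and $A_t^-=\overline{\bigcup_{s<t}A_s}$. Their frontiers and $\partial V_+$ project to a co-oriented minimal lamination of $V_+/G$. Each complementary region lifts to a component of some $A_t^+\setminus A_t^-$. The stabiliser of this lift fixes $t$, so it is trivial or cyclic.

Outside a compact set, a complementary region is a thin $I$-bundle of finite volume. Truncate it along vertical annuli of arbitrarily small area, discarding only non-compact pieces. Let $R_+$ and $R_-$ be the upper and lower boundaries of what remains.

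Remove $k$ consecutive fundamental domains of the lift from $A_t^+$, or add them to $A_t^-$. Both sets are ground states, and the two ends contribute a bounded error. Letting $k\to\infty$ gives $E(R_+)=E(R_-)$, up to the area of the annuli. For a trivial stabiliser the same holds with $k=1$.

Now sum over the complementary regions. By Poincar\'e--Hopf, the differences $\chi(R_+)-\chi(R_-)$ add up to $\chi(\partial V_+/G)$. The unit normal of the lamination extends to a Lipschitz vector field, whose divergence vanishes almost everywhere on the lamination. By the divergence theorem, the differences of areas add up to $\area(\partial V_+/G)$. Thus $E(\partial V_+/G)=0$, a contradiction.

So $A_0$ contains points of arbitrarily large height, while its approximants can be chosen with trace in $\{f\le1\}$. Translate their highest points into a compact set and take a limit. We obtain a mountain in $V_-$. Hence $V_-\in\mathcal V$, and $A_0$ is a neighbourhood of $V_\eta$.

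\emph{Step 3: a sweep by compact pieces.} A minimising surface in $V$ which enters the collar stays nearly parallel to $\partial V$ over a large disc, unless it reaches its own boundary. As in Lemma \ref{compactness}, there is at most one such sheet. So there is $R$ with the following property.
\begin{itemize}
\item[$(*)$] Let $C\subset V$ be minimising, and let $x\in C$ lie in the collar. Then either $C$ contains the normal segment from $x$ to $V_\eta$, or a path in $C$ of length at most $R$ joins $x$ to the trace.
\end{itemize}

Choose a compact region $P\subset V$ whose translates cover $V$, with size bounded independently of $\eta$, which meets the collar in whole normal segments. Choose $s'\in\R$ with trivial stabiliser. Then choose $s$ in another free orbit, so large that $gs'<s$ whenever $gP$ comes within $R+1$ of $\{f\le1\}$. Fix $g_0$ with $g_0s'>s$. By Step 2 there is an approximant $C\subset\operatorname{int}V$ of $A_0$, with trace in $\{f\le1\}$, which contains a neighbourhood of $g_0P\cap V_\eta$.

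Sweep out $V$ by adding $gC$ at time $gs$ and $gP$ at time $gs'$, filling cavities as they appear. The pieces are locally finite. From any point there is a path to infinity on which $f$ is bounded below, so no point is present at all times. Thus every point of $V$ is added at exactly one step. Euler characteristic is additive, and each piece of frontier away from $\partial V$ is created once and destroyed once. Therefore
\begin{equation}\label{conservation}
(\text{change of $E$ on adding }C)+(\text{change of $E$ on adding }P)=E(\partial V/G)\ge e_0.
\end{equation}

When $P$ is added, a neighbourhood of $P\cap V_\eta$ is already present. The $R$-neighbourhood in $V$ of the trace of each earlier $gC$ is covered by earlier translates of $P$. So, by $(*)$, the set already present meets each normal segment of $P$ in an interval starting at $V_\eta$. Adding $P$ therefore changes the frontier by an isotopy and increases the area by at most $O(\eta)$.

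Let $B$ be the set present just before $C$ is added. It contains the trace of $C$ in its interior. Suppose that a component $Q$ of $B\cap C$ misses this trace, and consider the earliest piece meeting $Q$. If it is $gC$, then by Lemma \ref{exchange}(2) $Q$ meets the trace of $gC$, and hence an earlier translate of $P$. If it is $gP$, then by $(*)$ $Q$ meets $gP\cap V_\eta$, and hence an earlier translate of $C$. Both are impossible.

Lemma \ref{union} now shows that adding $C$ does not increase $E$. For small $\eta$ this contradicts \eqref{conservation}.
\end{proof}

\begin{cor}\label{height}
There is an integer $H$ such that, if $f\le t$ on the trace of a minimising region, then $f\le t+H$ on the region. The same holds for $-f$.
\end{cor}

\begin{proof}
Otherwise, translate the highest points of a sequence of counterexamples into a compact set. The traces go to infinity and the limit is a mountain. Proposition \ref{mountain} applies equally to $-f$.
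\end{proof}

\subsection{Construction of the foliation}

\begin{prop}\label{foliation}
$M$ has a co-oriented taut foliation $\F$ without compact leaves, containing an essential lamination $\Lambda$ by minimal surfaces, such that:
\begin{enumerate}
\item $\F$ is transverse to $\partial M$, its boundary is positively transverse to the meridians, and $\Lambda\cap\partial M$ has a closed leaf of slope $m$;
\item every leaf of $\Lambda$ meets $\partial M$ and has trivial or cyclic fundamental group;
\item some region $A\subset\tM$ bounded by leaves of $\widetilde\Lambda$ meets each boundary plane in a half-plane, and $\{f\le-c\}\subset A\subset\{f\le c\}$ for some $c$.
\end{enumerate}
\end{prop}

\begin{proof}
Take minimising regions in larger and larger windows, with traces approximating $\{f\le t\}$. By Corollary \ref{height} they subconverge to a ground state lying between $\{f\le t-H-1\}$ and $\{f\le t+H+1\}$.

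Let $A_t$ be the hull of the union of all ground states which lie in $\{f\le t+H+1\}$ and meet $\partial\tM$ inside $\{f\le t\}$. This family is increasing and equivariant, and $A_t$ meets $\partial\tM$ in $\{f\le t\}$. By Corollary \ref{height}, $A_0$ satisfies (3).

The frontiers of the $A_t$ and their limits project to a co-oriented lamination $\Lambda_\varepsilon$. Distinct leaves may share a boundary curve, so we remove a thin collar from $M$. The uniform boundary estimates then give (1) for $\Lambda_\varepsilon$.

We claim that $\Lambda_\varepsilon$ is essential for some $\varepsilon$. The curvature bounds are independent of $\varepsilon$, so along a sequence $\varepsilon\to0$ the laminations converge to a minimal lamination $\Lambda_0$. We check the conditions of Gabai and Oertel \cite{GO} for $\Lambda_0$.
\begin{itemize}
\item The lifts of the leaves are non-compact. So there are no sphere or disc leaves, and the complementary regions are irreducible. There is no compressible torus leaf, by the maximum principle, and no Reeb annulus on $\partial M$.
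\item A compressing disc for a boundary leaf gives discs of bounded area with boundary on leaves of $\Lambda_\varepsilon$. These are eventually light. By Lemma \ref{exchange}(1) their boundaries bound discs of bounded area in the leaves. In the limit, the original curve is null-homotopic in its leaf.
\item Suppose there is a monogon. Push the corresponding leaf of $\widetilde\Lambda_\varepsilon$ across a fixed compact part of it, and then across a large disc in the thin $I$-bundle containing its tail. This isotopy lowers the area, which is impossible.
\item There is no boundary compression. The two sides of a gap of $\Lambda_\varepsilon\cap\partial M$ are co-oriented one into the gap and one out of it, so no arc in the boundary leaves of that complementary region joins them.
\end{itemize}
Thus $\Lambda_0$ is essential. After splitting along finitely many discs it is fully carried by an essential branched surface, which also fully carries $\Lambda_\varepsilon$ far along the sequence. By \cite{GO}, such a $\Lambda=\Lambda_\varepsilon$ is essential.

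The leaves and complementary regions of $\Lambda$ are now $\pi_1$-injective. Their groups fix a level $t$, so they are trivial or cyclic. No leaf is closed. No leaf is compact with boundary either, since its boundary would be a non-zero multiple of $m$ in $H_1(M)$.

Each complementary region is therefore a product, or a solid torus with parallel non-meridional sutures to which non-compact product pieces are attached. Fill the solid tori with stacks of saddles \cite{Ga} and extend over the product pieces. This gives $\F$.

Finally, suppose that some leaves of $\Lambda$ miss $\partial M$. They form a co-oriented essential sublamination by planes and annuli. Since $M$ is atoroidal, the core of its complementary region at $\partial M$ is $T^2\times I$. This core has an even, positive number of sutures, whose slope fixes a level and so equals $m$. The sublamination then remains essential in the meridional filling $S^3$, contradicting \cite{GO}.
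\end{proof}

\subsection{The Euler class}

Let $e$ be the Euler class of $T\F$, relative to the direction tangent to $\partial M$, evaluated on $\Sigma$.

\begin{lemma}\label{euler}
$e=\chi(\Sigma)$.
\end{lemma}

\begin{proof}
The boundary foliation has a closed leaf of slope $m$ and no Reeb annuli. So it is positively transverse to a circle fibration with fibre $h=\mu+3m$.

Blow up a leaf of $\Lambda$ containing a closed boundary curve. This curve generates the fundamental group of the leaf, so we may prescribe the holonomy of the inserted $I$-bundle. We can thus divide the fibre into three intervals, on which the holonomy along $m$ is a homeomorphism $\kappa$, a conjugate of $\kappa^{-1}$, and the identity. The holonomy is then $(\kappa\omega\kappa^{-1})\omega^{-1}$, where $\omega$ is a rotation of order three.

Consequently $\F$ extends horizontally over the Seifert manifold $D^2(\frac13,-\frac13)$, glued with fibre $h$ and rational longitude $m$. We obtain a taut foliation on a closed manifold $Y$ with $|H_1(Y)|=r=9(2g-1)$.

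Removing the appropriate singular fibre from $Y$ leaves the exterior of the $(3,6g-2)$-cable $K'$ of $K$. The filling slope has distance $3$ from the cabling slope $r+3$, so $Y=S^3_r(K')$. By Theorem \ref{facts}(4), $K'$ is an L-space knot, and its genus $g'$ satisfies $r=2g'-3$.

By the integer surgery formula \cite{OS-int}, the reduced Floer homology of $Y$ is supported in the $\mathrm{Spin}^c$ structures labelled $g'-1$ and $g'-2$. Their first Chern classes are dual to $\pm\mu'$, where $\mu'$ is the meridian of $K'$. The $\mathrm{Spin}^c$ structure of a taut foliation carries reduced homology \cite{OS-genus,Bo,KR}. So the Euler class of our foliation is dual to $\pm\mu'$.

On the other hand, it is dual to $e\mu-h+c_1+c_2$, where $c_1$ and $c_2$ are the singular fibres. In $H_1(Y)$ we have $\mu=h=3\mu'$, $c_1=(6g-2)\mu'$ and $c_2=\mu'$. Hence
\[ 3(e+2g-1)-1\equiv\pm1\pmod{9(2g-1)}. \]
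Reducing modulo $3$ fixes the sign, and then $e\equiv1-2g$ modulo $3(2g-1)$. Thurston's inequality \cite{Th} gives $|e|\le2g-1$, so $e=1-2g$.
\end{proof}

\begin{lemma}\label{order}
If a leaf $L$ of $\widetilde\Lambda$ meets three boundary planes, their cyclic order around $L$ is the same as around $\widetilde\Sigma$.
\end{lemma}

\begin{proof}
Take $\Sigma$ of least area. Join the three planes by a tripod in $L$ and by a tripod in $\widetilde\Sigma$. Choose a window $W$ containing both tripods, together with paths in the planes joining corresponding feet. By convexity, $L$ and $\widetilde\Sigma$ meet $W$ in discs. So both tripods are unknotted in $W$, and they are isotopic with their feet staying on the planes.

Pass to a finite cover in which $W$ embeds. Isotope the preimage of $\Sigma$ until it contains a hexagonal neighbourhood of the tripod in $L$, and double along the boundary. We obtain a closed incompressible surface $S$ in a tautly foliated manifold, containing a pair of pants which lies in a leaf. By Lemma \ref{euler}, the Euler class evaluates to $\chi(S)$ on $S$.

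Suppose the cyclic orders differ. Then $S$ and the leaf orient the pair of pants oppositely, so it contributes $+1$ to the Euler class, relative to the tangent vectors of its boundary. On its complement $S'$, whose boundary lies in a leaf, Thurston's inequality gives at least $\chi(S')=\chi(S)+1$. The total is at least $\chi(S)+2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rotation}]
Write $\tM=\widetilde\Sigma\times\R$ with vertical flow lines, and suppose that $\rho(\gamma)<0$. By Lemma \ref{action}, $f$ runs from $+\infty$ to $-\infty$ along a lift $\widetilde\gamma$. So $\widetilde\gamma$ has intersection number $-1$ with the frontier $S(A)$ of the region in Proposition \ref{foliation}(3). It also leaves every bounded neighbourhood of $S(A)$, so this number is invariant under bounded homotopies of $S(A)$.

By Proposition \ref{foliation}(2) and compactness, every point of a leaf is at uniformly bounded distance from the boundary of that leaf. The arcs dual to the Voronoi decomposition defined by the boundary lines cut $S(A)$ into polygons of bounded size.

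Straighten each arc, by a bounded homotopy, to a geodesic of the singular flat metric on a nearby fibre. The monodromy is affine, so these geodesics project to geodesics of $\widetilde\Sigma$. By Lemma \ref{order}, the vertices of each projected polygon are in positive cyclic order. Its boundary therefore has non-negative winding number about every point. After a small perturbation, $\widetilde\gamma$ meets each polygon non-negatively, a contradiction.
\end{proof}

The class $d\mu+\lambda$ is a limit of positive multiples of classes of regular orbits. So we also have $\rho(K)\ge0$, that is, $d\ge2g-1$.

\section{Application of Theorem \ref{rotation}}

Until Proposition \ref{hyperbolic} is proved, $K$ is a hyperbolic L-space knot of genus $g\ge3$ with
\begin{equation}\label{alexander}
\Delta_K(t)=1-t+t^2-\dots+t^{2g}.
\end{equation}

\subsection{A holomorphic curve of genus one}

We first fix a bound $N$ on degrees. For each of the finitely many orbits $\alpha$ of degree two, blow up $\alpha$ and the singular orbits. The cone of homology directions of the resulting flow is generated by finitely many closed orbits \cite{Fr}. Take $N$ larger than their degrees. When $\lk(\cdot,\alpha)$ is positive on the cone, only finitely many orbits link $\alpha$ once, and we take $N$ larger than their degrees too.

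Call an orbit \emph{rotating} if its return map permutes its stable prongs non-trivially; a regular orbit has two prongs. Near $K$, the singular orbits and the orbits of degree two, the return map is a rotation composed with a Hamiltonian flow. We smooth these Hamiltonians as in \cite{CC}, and enlarge the collar of $\partial\Sigma$.

There is no flux obstruction because $\Delta_K(1)=1$. So the resulting map is the return map of a Reeb flow on the tight $S^3$ \cite{CHL}. We can make this flow non-degenerate, with the following properties.
\begin{enumerate}
\item $K$ and the rotating orbits among those above are elliptic, with invariant neighbourhoods as in Section \ref{ss:ech}. Their rotation is close to that of the prongs, and $\theta_K>d$.
\item A non-rotating orbit with $p$ prongs is replaced by $p-1$ parallel positive hyperbolic orbits with the same rotation number.
\item The other orbits of $\Phi$ of degree at most $N$ are unchanged. Any remaining Reeb orbit of degree at most $N$ has degree greater than two. It lies near an orbit in (1), and has approximately the rotation number of the corresponding multiple.
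\end{enumerate}
There are no orbits of degree one. By Theorem \ref{rotation}, all orbits of degree at most $N$ have $\CZ\ge0$.

Filter the complex by $K$. The graded pieces are copies of the complexes $\mathcal C_j=\mathcal C(K,j\mu)$.

\begin{lemma}\label{graded}
The homology of each $\mathcal C_j$ lies in even degree, and the homology of each filtration level injects into $ECH(S^3)$. Moreover, there is an orbit $\alpha$ of degree two with $I(\alpha)=2$ and $\langle U\alpha,\emptyset\rangle=1$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{sutured} with a slope $\sigma$ so close to $\theta_K$ that all new orbits have degree greater than $j$. Since $\sigma>2g-1$, Theorem \ref{facts}(3) shows that the dimension of $H(\mathcal C_j)$ is the absolute value of its Euler characteristic. By the Lefschetz formula, the Euler characteristic is the coefficient of $t^j$ in $\Delta_K(t)/(1-t)$, which is $0$ or $1$. So all the graded homology is even, and the spectral sequence degenerates.

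By \eqref{alexander} there is a cycle $z$, a sum of orbits of degree two, whose class is independent of $[\emptyset]$. Hence $U[z]\ne0$. Put the base point in the invariant neighbourhood of $K$. By the blocking lemma, the curves counted by $Uz$ meet $\R\times K$, so they lower the degree. Thus $Uz=\emptyset$, and some term of $z$ is the required $\alpha$.
\end{proof}

Let $\mathcal M$ be the moduli space of curves with $I=2$ from $\alpha$ to $\emptyset$, and put $a=\lk(\cdot,\alpha)$. Let $p$ be the number of prongs of $\alpha$, and let $k_0=\sum_{\gamma_i\ne\alpha}(p_i-2)a(\gamma_i)$. Positivity of intersections gives $k_0\ge0$.

\begin{lemma}\label{cases}
The curves in $\mathcal M$ have genus one, and one of the following holds:
\begin{enumerate}
\item[\rm(I)] $p=2$, $k_0=1$, $\rho(\alpha)=1/2$ and $\theta(\alpha)=3/2$;
\item[\rm(II)] $p=3$, $k_0=0$, $\rho(\alpha)=1/3$ and $\theta(\alpha)=4/3$.
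\end{enumerate}
\end{lemma}

\begin{proof}
If the genus is $h$, then \eqref{index} gives $\CZ(\alpha)=3-2h$ and $\slk(\alpha)=2h-1$. So $\alpha$ is rotating, and $h\le1$ because $\CZ(\alpha)\ge0$. Formula \eqref{rho} reads
\[ 2\rho=2-(p-2)\theta-k_0. \]
If $h=0$, then $\rho>1$ and $\theta=\rho-1>0$, which is impossible. If $h=1$, then $0<\rho<1$ and $\theta=\rho+1$, so $p\rho=4-p-k_0$. This leaves the two cases listed.
\end{proof}

\begin{lemma}\label{planes}
No holomorphic plane with $I=1$ is asymptotic to an orbit of degree two.
\end{lemma}

\begin{proof}
Let $\beta$ be the asymptotic orbit of such a plane. Then $\CZ(\beta)=2$ and $\slk(\beta)=-1$.

Realise the contact form on a star-shaped hypersurface in $\R^4$. The planes in $\R^4$ asymptotic to $\beta$ form a $1$-manifold. Consider the top level of a limiting building. By positivity of intersections with $K$, it has at most one negative end, of degree two. If it has one, it is a cylinder disjoint from $K$ between freely homotopic orbits. Such a cylinder has index zero and is trivial.

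The ends of the $1$-manifold therefore correspond to the planes in $\R\times S^3$ up to translation, and there is a second plane. The two planes project to disjoint embedded discs $D$ and $D'$, transverse to the flow, which approach $\beta$ through opposite quadrants \cite{HWZ,Si}. Their union with $\beta$ is a sphere meeting $K$ in four points.

By Theorem \ref{facts}(5), this sphere bounds a ball in which a disc separates the two arcs of $K$. Let $Q$ be the exterior of the arcs in this ball, enlarged slightly to contain $\beta$. The flow enters $Q$ through one disc and leaves through the other, say $D'$, and $Q$ is an isolating block. By the Lefschetz formula \cite{Fr-zeta}, for every representation of $\pi_1(Q)$, the zeta function of the closed orbits in $Q$, weighted by $t^{\deg}$, agrees up to a unit with the torsion of $(Q,D'\cap Q)$.

If the arcs are unknotted, $\pi_1(Q)$ is free on meridians $x$ and $y$. As for two-bridge knots, $\pi_1(D'\cap Q)$ is generated by $x$ and $wyw^{-1}$, where $w=y^{\pm1}x^{\pm1}\cdots y^{\pm1}x^{\pm1}$ has length $2l\ge0$. Fox calculus gives the untwisted torsion
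\[ \sum_{i=0}^{2l}(-t)^{e_i}, \]
where the $e_i$ are the partial exponent sums of $w$. A local knot on an arc must be $K$ itself, and it multiplies the torsion by $\Delta_K=1-t+\cdots$.

There are no orbits of degree one, so the coefficient following the lowest one vanishes. This forces $l=0$ and excludes a local knot. Then $D'\cap Q\to Q$ is a homotopy equivalence, and all the twisted torsions are trivial.

Characters of finite quotients separate conjugacy classes in a free group. So the indices of the degree two orbits in each free homotopy class of $Q$ add up to zero. But every orbit freely homotopic to $\beta$ is positive hyperbolic, a contradiction.
\end{proof}

\begin{lemma}\label{pencil}
Every Reeb orbit $\gamma\ne\alpha$ has $a(\gamma)\ge1$. If $a(\gamma)=1$, then every connected embedded holomorphic curve whose only positive end is $\gamma$ is a plane or a cylinder.
\end{lemma}

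\begin{proof}
A sequence in $\mathcal M/\R$ can break only into two curves with $I=1$, along an orbit $\beta$ of degree two. The upper curve avoids $K$. It is not a cylinder, because freely homotopic orbits of degree two have the same index. So it has genus one and the lower curve is a plane, contradicting Lemma \ref{planes}.

Thus $\mathcal M/\R$ is a finite union of circles. The evaluation map of the universal curve is proper over $\R\times(S^3\setminus\alpha)$, and has odd degree by Lemma \ref{graded}. Hence some curve of $\mathcal M$ meets $\R\times\gamma$, and $a(\gamma)\ge1$.

Now let $C'$ be a curve as in the statement. Each $C\in\mathcal M$ has intersection number $\lk(\alpha,\gamma)=1$ with $C'$, so it meets $C'$ transversally in a single point. This defines a map $\mathcal M\to C'$. It is proper and of odd degree over $C''=C'\setminus(\R\times\alpha)$.

The curves of $\mathcal M$ may themselves cross $\R\times\alpha$, so we check what happens at the missing points. When $C$ is translated upwards, its intersection with $C'$ tends to the positive end. When $C$ is translated downwards, the intersection tends to a negative end or to a point of $C'\setminus C''$. So the map extends continuously from the cylinders of $\mathcal M$ to spheres, with values in the compactification of $C'$, and its total degree is odd. Therefore $C'$ has genus zero.

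Finally, the filtration by $\alpha$ shows that the negative ends of $C'$ have total level at most $1$. Since $\theta_\alpha>1$ and every other orbit has $a\ge1$, there is at most one negative end.
\end{proof}

\subsection{A surface of section of genus one}

By Lemma \ref{pencil}, in case (I) there is exactly one singular orbit $Z$. It has three prongs, and $a(Z)=1$. In case (II), $\alpha$ is the only singular orbit.

Let $X$ be obtained from $M$ by blowing up $\alpha$, and also $Z$ in case (I). Let $\delta_K$, $\delta_\alpha$ and $\delta_Z$ be the primitive closed orbits on its boundary tori.

By Lemma \ref{pencil} and the choice of $N$, the class $a$ is positive on all homology directions of $\Phi$ in $X$. So it is dual to a cross-section $F$ \cite{Fr}. The boundary of $F$ consists of a longitude of $\alpha$, two meridians of $K$, and in case (I) a meridian of $Z$.

Collapse the boundary circles of $F$ to points. The return map $\psi$ is pseudo-Anosov, with two one-pronged points coming from $K$. In case (I) it has three prongs at $Z$ and $p\theta=3$ prongs at $\alpha$. In case (II) it has $p\theta=4$ prongs at $\alpha$. By the Euler--Poincar\'e formula, the closed surface is a torus.

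The invariant quadratic differential is thus $u\,dz^2$, where $u$ is an elliptic function of degree two. The covering involution $\iota$ of $u$ preserves the differential. It is the only holomorphic involution which has fixed points and exchanges the two poles, so it commutes with $\psi$. It induces an involution of $X$ preserving the flow, which in case (I) exchanges the tori of $\alpha$ and $Z$.

\begin{lemma}\label{dichotomy}
We have $\rho(K)>0$, and one of the following holds:
\begin{enumerate}
\item[\rm(A)] all orbits of $\Phi$ have $\rho>0$, and some orbit $\gamma$ has $a(\gamma)=1$ and $\rho(\gamma)<1$;
\item[\rm(B)] we are in case {\rm(I)}, and some orbit $\gamma$ has $a(\gamma)=1$ and $\rho(\gamma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{rho}, in case (I) the class $n$ takes the value $1$ on the components of $\partial F$ at both $\alpha$ and $Z$. In either case, then, $\iota^*n-n$ vanishes on every component of $\partial F$. It extends over the closed torus bundle $S^3_0(\alpha)$, so it is a multiple of $a$. As it is anti-invariant and $a$ is invariant, $\iota^*n=n$.

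In case (I), $a(\delta_\alpha)=3$ and $n(\delta_\alpha)=2$. The same then holds for $\delta_Z$, and so $\rho(Z)=1/3$.

The quotient $F/\iota$ is an annulus, on which $\psi$ induces an area-preserving homeomorphism $\bar\psi$. The class $n$ descends to its mapping torus and takes the value $\pm1$ on the core of the annulus. So $n/a$ is the rotation number for a lift of $\bar\psi$ to the universal cover. On one boundary circle it equals $\rho(K)$. On the other it equals $2/3$ in case (I) and $1/2$ in case (II).

Let $b$ be the mod $2$ class of the double cover, defined away from the branch locus. The orientation class of the stable line field of $\bar\psi$ is
\[ w_1=n+b\pmod2. \]
Indeed, $w_1-n$ pulls back to zero, and it is non-zero around a branch point, which is one-pronged. The prong at $K$ gives a closed loop with $a=1$, $w_1=0$ and $b=1$. Hence $\rho(K)$ is odd, and therefore positive.

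Suppose $\bar\psi$ has an interior fixed point with $n=j$, where $j$ is not a boundary rotation number. We claim that $\Phi$ has an orbit with $a=1$ and $n=j$. This is clear if the Nielsen class contains a branch point. Otherwise the class consists of hyperbolic points whose indices add up to zero. Both values of $w_1$ then occur, so some point has $b=0$ and lifts to a fixed point of $\psi$. This proves the claim.

If some orbit has $\rho=0$, the lift of $\bar\psi$ has a periodic point. By Brouwer's theorem it has a fixed point, so there is an orbit with $a=1$ and $n=0$. In case (II), \eqref{rho} would give this orbit degree one. So we are in case (I), and (B) holds.

Suppose now that all orbits have $\rho>0$. In case (I) take $\gamma=Z$. In case (II) the Euler--Poincar\'e formula on $\Sigma$ gives $d=4g-4$, so $\rho(K)=2g-3>1$. By the Poincar\'e--Birkhoff theorem, $\bar\psi$ has a fixed point with $n=1$. The claim gives an orbit with $a=1$ and $\rho=1/2$.
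\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{hyperbolic}
No hyperbolic L-space knot of genus $g\ge3$ satisfies \eqref{alexander}.
\end{prop}

\begin{proof}
\emph{Suppose that (A) holds.} Then $\CZ(\gamma)=1$. All covers of $K$ and all orbits of degree at most $N$ have $\CZ\ge1$. By Lemma \ref{pencil} and \eqref{index}, no curve of positive index has $\gamma$ as its only positive end. Hence $\partial\gamma=0$ and $U\gamma=0$.

Consider a curve in $\mathcal C_{\deg\gamma}$ with negative end $\gamma$, genus $h$ and $l$ positive ends. Its index is at least $2h+2l-2$. If the index is one, the curve is a cylinder whose positive end has $\CZ=2$. But that end is freely homotopic to $\gamma$ in $M$, so by Lemma \ref{action} it has $\CZ=1$.

Thus $\gamma$ is not a boundary in $\mathcal C_{\deg\gamma}$. By Lemma \ref{graded}, $[\gamma]$ and $[\emptyset]$ are independent elements of $\ker U$, a contradiction.

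\emph{Suppose that (B) holds.} Among the orbits with $a=1$ and $\rho=0$, choose $\gamma$ of least degree $k$. As above, $\partial\gamma=0$. Since $\gamma$ is positive hyperbolic, it has odd grading. So it is a boundary in $\mathcal C_k$ by Lemma \ref{graded}.

We have $n=\deg-\lk(\cdot,Z)$, and $n\ge0$ on all orbits of degree at most $N$. The filtration by $Z$ therefore shows that the orbit sets with $n=0$ span a quotient complex $\mathcal Q$ of $\mathcal C_k$. All their orbits have $\CZ=0$. The complex $\mathcal Q$ is filtered by $a$. Its graded pieces are complexes $\mathcal C(L,A)$, where $L=K\cup\alpha\cup Z$ and $n(A)=0$.

We claim that these pieces are acyclic when $a(A)\ge4$. Apply Theorem \ref{sutured} with slopes $\sigma_i$ parallel to $\partial F$, oriented so that $n(\sigma_i)=1$. The new orbits have $n>0$ and non-negative degree, so they do not occur in class $A$. It suffices to show that $A$ is outside the support of the sutured homology.

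By Lemma \ref{pencil}, this support lies in $\{a\ge0\}$, and its part with $a=0$ consists of sums of distinct $\sigma_i$. Its width in the direction $a$ is at most $-\chi(F)=4$ \cite{FJR}. It is centrally symmetric, as link Floer homology is.

The Euler characteristic is $\Delta_L\prod_i(1-\sigma_i)$, where the multivariable Alexander polynomial $\Delta_L$ has lowest term $1$. Since $X$ is fibred, the highest term of $\Delta_L$ is dual to minus the Euler class of the fibration. Computing with the stable line field, this term is
\[ c=\tfrac12(\delta_K+\delta_\alpha+\delta_Z),\qquad a(c)=4,\qquad n(c)=\rho(K)+2. \]
By symmetry, every class in the support with $a\ge4$ is $c$ plus a sum of distinct $\sigma_i$. Such a class has $n>0$, which proves the claim.

Hence $\gamma$ is the boundary in $\mathcal Q$ of a chain with $a\le3$. By \eqref{index}, a curve of index one in $\mathcal Q$ with negative end $\gamma$ is a pair of pants. Its positive ends $\gamma'$ and $\gamma''$ satisfy $a(\gamma')+a(\gamma'')\le3$. One of them has $a=1$, $\rho=0$ and degree less than $k$, contradicting the choice of $\gamma$.
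\end{proof}

\begin{prop}\label{satellite}
No satellite L-space knot satisfies \eqref{alexander}.
\end{prop}

\begin{proof}
Let $K=P(C)$, and let $P_j$ be the knot obtained from the pattern by $j$ full twists. Apply the L-space gluing theorem \cite{HRW} to a large surgery on $K$. It shows that $C$ is an L-space knot. It also shows that the slopes $0$ and $1$, which are not interior L-space slopes of $C$, give L-space fillings of the other side. Thus $P_0$ and $P_{-1}$ are L-space knots, possibly trivial. By \cite[Theorem 7.4]{BM}, $P$ is a closed braid on $w\ge2$ strands.

From $\Delta_K(t)=\Delta_{P_0}(t)\Delta_C(t^w)$ we get
\[ \Delta_{P_0}\equiv1-t+\dots+(-t)^w+t^w\pmod{t^{w+1}}. \]
By Theorem \ref{facts}(2), $w$ is odd and $2g(P_0)\le w-1$.

Let $x$ be the exponent sum of the braid. The slice--Bennequin inequalities for $P_0$ and for the mirror of $P_{-1}$ give
\[ x-(w-1)\le2\tau(P_0)\le w-1,\qquad 0\le2\tau(P_{-1})\le x-w(w-1)+(w-1). \]
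So $(w-1)^2\le x\le2(w-1)$, which forces $w=3$, $x=4$ and $g(P_0)=1$. Then $P_0$ is the trefoil, and the braid is conjugate to $(\sigma_1\sigma_2)^2$ \cite{BiM}. So $K$ is the $(3,2)$-cable of $C$, contradicting Theorem \ref{facts}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{trefoil} and \ref{cinquefoil} we may assume $g\ge3$. The groups $\HFK(K)$ are thin, so they determine the full knot Floer complex \cite{Pe}. Hence $K$ is an L-space knot satisfying \eqref{alexander}. By Propositions \ref{hyperbolic} and \ref{satellite} it is a positive torus knot. Such knots are determined by their Alexander polynomials.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
The groups of an L-space knot are determined by its Alexander polynomial \cite{OS-lens}. They are thin only when consecutive exponents differ by one, in which case they are the groups of $T(2,2g+1)$. Now apply Theorem \ref{main}.
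\end{proof}

\end{document}
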